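\documentclass[11pt]{article}
\usepackage[a4paper,hmargin=0.8in,top=1in,bottom=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\avg}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\ent}{ent}

\title{The LSI with the sharp exponent for the critical Ising model\\ in four dimensions}
\author{Claude}
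\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbour Ising model on $\Z^4$ satisfies a logarithmic Sobolev inequality (LSI) with constant $L^{2+o(1)}$ at the critical point, in a box of side $L$ with any boundary condition, and with constant $(\beta_c-\beta)^{-1+o(1)}$ uniformly in the volume for $\beta<\beta_c$. Both exponents are optimal. Thus the critical Glauber dynamics mixes in polynomial time and its dynamical exponent is $z=2$. The proof decomposes the measure by weak observations of block spins. Such observations generate antiferromagnetic couplings, and we replace these by random ferromagnets using a two-arm estimate for the FK representation.
\end{abstract}

\section{Main result and proof}

Let $\Lambda\subset\Z^4$ be a box, that is, a product of four finite intervals. The Ising model with boundary condition $\tau\in[-1,1]^{\Lambda^c}$ is the measure on $\{\pm1\}^\Lambda$ given by
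\[
\nu(\sigma)\propto\exp\Bigl(\beta\sum_{\{x,y\}\subset\Lambda,\,x\sim y}\sigma_x\sigma_y+\beta\sum_{x\in\Lambda,\,y\notin\Lambda,\,x\sim y}\sigma_x\tau_y\Bigr).
\]
Let $\beta_c$ be the critical point. Write $\ent_\nu(F)=\nu(F\log F)-\nu(F)\log\nu(F)$, and let $\nabla_xF$ be the change of $F$ when the spin at $x$ is flipped.

\begin{theorem}\label{thm}
There are $c,C>0$ with the following property. Let $0\leq\beta\leq\beta_c$, $L\geq2$ and $\cL=\min\{L,(\beta_c-\beta)^{-1/2}\}$. For every box $\Lambda$ with sides at most $L$ and every boundary condition,
\begin{equation}\label{e:LSI}
\ent_\nu(F^2)\leq C\cL^2\,e^{C(\log\cL)^{1-c}}\sum_{x\in\Lambda}\nu(|\nabla_xF|^2).
\end{equation}
For a cube of side $L$ with $\tau=0$, the best constant in \eqref{e:LSI}, and in the spectral gap inequality, is at least $c\cL^2(\log2\cL)^{-C}$.
\end{theorem}

The value $z=2$ in four dimensions is a classical prediction \cite{HH}, but we are not aware of any earlier polynomial upper bound in this dimension. Polynomial mixing at $\beta_c$ was proved for $d=2$ by Lubetzky and Sly \cite{LS}. For the lower bound $z\geq2$ in all dimensions, see \cite{MSW}.

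Our starting point is the decomposition by Gaussian convolution that Bauerschmidt and Bodineau \cite{BB} used at high temperature. They obtained the gap exponent of a \emph{hierarchical} four-dimensional model by iterating it \cite{BBh}. The closest result to ours is that of Bauerschmidt and Dagallier \cite{BD}. They bound the LSI constant of the Ising model in terms of $\exp(C\int_0^\beta\chi)$, where $\chi$ is the susceptibility. This is polynomial for $d\geq5$. For $d=4$ it gives $\exp(C\log^2\cL)$, and it would remain superpolynomial with the predicted asymptotics $\chi\approx(\beta_c-\beta)^{-1}|\log(\beta_c-\beta)|^{1/3}$.

\begin{corollary}
Consider the heat-bath dynamics on $\Z^4$ with rate one per site. At $\beta_c$, its mixing time in a cube of side $L$ is at most $L^{2+o(1)}$ for every boundary condition, and equals $L^{2+o(1)}$ for the free one. In infinite volume, its spectral gap is $(\beta_c-\beta)^{1+o(1)}$ as $\beta\uparrow\beta_c$.
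\end{corollary}

\begin{proof}
The flip rates are bounded above and below. Up to constants, the mixing time is at least the inverse gap and at most the LSI constant times $\log L$ \cite{DS}. The inequality \eqref{e:LSI} passes to infinite volume. Testing with the magnetisation shows that the gap is at most $C/\chi\leq C(\beta_c-\beta)$.
\end{proof}

The idea of the proof is as follows. Observing \emph{block averages} of the spins with Gaussian noise, up to precision $t$, adds a mass $t$ to the slow modes. The model is nearly Gaussian at large scales, so the covariance should then have norm about $1/t$. This norm bounds the rate at which the observation removes variance \cite{Eldan,CE}, and a rate $1/t$ gives $z=2$. The difficulty is that the observation also produces a random field. The inequality of Ding, Song and Sun \cite{DSS} controls arbitrary fields, but only in ferromagnets, whereas a mass for a block average is antiferromagnetic.

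We therefore use a different observation (Proposition~\ref{p:split}). It either reveals a little about a block average, or it reveals the FK configuration around the block, which says almost nothing about distant spins. Every outcome is a ferromagnet, and on average the mass is exactly the one wanted. A third, costly outcome is needed only when two large FK clusters meet the block, and Lemma~\ref{l:arm} shows that this is rare enough.

\subsection{Known estimates}

A \emph{ferromagnet} is a finite graph with edge weights $e^{J(\sigma_u\sigma_v-1)}$, $J\in[0,\infty]$. Its expectation in zero field is $\avg\cdot$ and its two-point function is $\Gamma$. For vertex sets, $\Gamma(A,B)$ is the two-point function after $A$ and $B$ have each been contracted to a vertex. We use the classical correlation inequalities, the Edwards--Sokal coupling and the switching lemma freely; see \cite{DC,ADC}. If $g$ is a vertex, $m=\Gamma(\cdot,g)$, and $\Gamma_g$ refers to the graph with $g$ deleted, the GHS inequality gives
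\begin{equation}\label{e:GHS}
\begin{gathered}
\Gamma(u,v)\leq\Gamma_g(u,v)+m(u)m(v),\qquad m(v)\leq\sum_uJ_{gu}\Gamma_g(u,v),\\
\partial m(v)/\partial J_{uu'}\leq m(u)\Gamma_g(u',v)+m(u')\Gamma_g(u,v).
\end{gathered}
\end{equation}
By FKG and \cite{DSS}, in every real external field,
\begin{equation}\label{e:DSS}
0\leq\cov(\sigma_u,\sigma_v)\leq\Gamma(u,v).
\end{equation}
Let $\bP^{A,B}$ be the law of two independent currents with sources $A$ and $B$. Connections refer to their sum. By switching and \cite[Proposition~A.3]{ADC},
\begin{equation}\label{e:RC}
\begin{aligned}
\Gamma(x,y)\,\bP^{xy,\emptyset}[u\lr x]&=\Gamma(x,u)\Gamma(u,y),\\
\Gamma(x,y)\,\bP^{xy,\emptyset}[u,v\lr x]&\leq\Gamma(x,u)\Gamma(u,v)\Gamma(v,y)+\Gamma(x,v)\Gamma(v,u)\Gamma(u,y).
\end{aligned}
\end{equation}

On $\Z^4$, let $|\cdot|$ be the sup norm, $B_\rho(x)$ its balls and $\partial B_\rho$ the inner boundary. Put $H(x,y)=(1+|x-y|)^{-2}$. Let $G$ be the infinite-volume two-point function. The sharp length $\xi_\beta$ is the least $k\geq1$ for which some set of diameter at most $2k$ has Simon--Lieb coefficient less than $1/2$. It is infinite at $\beta_c$ and agrees with the correlation length up to a logarithm. By \cite{DP},
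\begin{equation}\label{e:G}
G(x)\leq CH(0,x)e^{-c|x|/\xi_\beta},\qquad G(x)\geq\frac{c}{|x|^2\log|x|}\quad(2\leq|x|\leq\xi_\beta).
\end{equation}
By \cite[Theorem~1.4 and Lemma~2.16]{EGPS},
\begin{equation}\label{e:arm}
\avg{\sigma_0}^+_{B_\rho}\leq C(\log\rho)^{5/2}/\rho,\qquad\xi_{\beta_c-s}\leq Cs^{-1/2}\log(1/s).
\end{equation}

From now on $L$ is large and $n=\log L$. We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\leq n^CB$. Radii lie between $10$ and $10L$, and their rounding is ignored. A quantity is \emph{negligible} if it is $O(e^{-n^3})$.

To \emph{heat} a region at scale $\rho$ is to lower its couplings, assumed to be at most $\beta$, to at most $(\beta-s)_+$, where $s=n^{12}\rho^{-2}$. By \eqref{e:arm} and the Simon--Lieb inequality, correlations across a heated layer of width $c\rho$ are negligible, even after summation over sites.

\subsection{Dependence on boundary conditions}

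\begin{lemma}\label{l:dec}
(a) In a ferromagnet with any field, the law of $(\sigma_A,\sigma_B)$ for disjoint $A,B$ has the form $p(\sigma_A)p'(\sigma_B)e^{D}$ with $0\leq D\leq4J$, where $\tanh J=\Gamma(A,B)$. In particular the maximal correlation of $\sigma_A$ and $\sigma_B$ is at most $C\Gamma(A,B)$.

(b) Let a ferromagnet on a subgraph of $\Z^4$ have couplings at most $\beta$ in $\mathcal A=B_{4\rho}\setminus B_\rho$. For $U$ outside $B_{4\rho}$,
\[
\Gamma(B_\rho,U)\lesssim\rho^{-3}\sum_{w\in\mathcal A}\Gamma(w,U)+e^{-n^3}.
\]
The same holds with inside and outside exchanged. If all couplings are at most $\beta$, then
\begin{equation}\label{e:box}
\Gamma(B_\rho,x)\lesssim\rho/|x|^2\quad(|x|\geq5\rho),\qquad\Gamma(B_\rho,\partial B_{\rho'})\lesssim\rho/\rho'.
\end{equation}
\end{lemma}

\begin{proof}
(a) The logarithm $\psi$ of the joint law is supermodular. Hence $D=\psi(\sigma_A,\sigma_B)-\psi(\sigma_A,-)-\psi(-,\sigma_B)+\psi(-,-)$ lies between $0$ and its value $4J'$ at $(+,+)$. Contract $A$ and $B$, and add fields at the two new vertices that cancel their effective fields. Their covariance is then $\tanh J'$, so $J'\leq J$ by \eqref{e:DSS}.

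(b) Contract $B_\rho$ to $g$ and heat $B_{3\rho}\setminus B_{2\rho}$ continuously. At the end $\Gamma(g,U)$ is negligible. Throughout, $m\lesssim1/\rho$ in the heated region by \eqref{e:arm}. Integrating the last inequality of \eqref{e:GHS} gives the claim. The first bound in \eqref{e:box} follows by \eqref{e:G}. The second follows from the first and the exchanged version.
\end{proof}

The next lemma shows that even observables feel the boundary only at second order. A boundary condition on $B_\rho$ now means a configuration of spins on $\partial B_\rho$.

\begin{lemma}\label{l:bc}
Let $\rho'\geq n^C\rho$ with $C$ large. Let the couplings in $B_{\rho'}$ be at most $\beta$.

(a) The laws of $\sigma_{B_\rho}$ under two boundary conditions on $B_{\rho'}$ have ratio $1+\tilde O(\rho/\rho')$.

(b) The ratio is $1+\tilde O((\rho/\rho')^2)$ for the probability of any FK configuration on $B_\rho$, and for the expectation of $\cosh(\sum_{u\in B_\rho}h_u\sigma_u)$ with $h\geq0$.

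(c) If all couplings equal $\beta\geq\beta_c/2$, then $|\avg{\sigma_u-\sigma_v}^\tau_{B_\rho}|\lesssim|u-v|/\rho^2$ for all $\tau$ and $u,v\in B_{\rho/2}$.
\end{lemma}

\begin{proof}
(a) This follows from Lemma~\ref{l:dec}(a) and \eqref{e:box}.

(b) Both quantities are constant multiples of $Z^\tau(I)/Z^\tau$. Here $I$ is a ferromagnetic modification inside $B_\rho$: either its couplings are set to $0$ and $\infty$, or a new vertex is joined to it. Choose $\rho_1=\rho'/n^{C'}\geq100\rho$ with $\Gamma(B_{\rho_1},\partial B_{\rho'})\leq1/2$.

First let $Z(I,\pi)$ be the zero-field partition function of $B_{\rho_1}$ with the classes of a partition $\pi$ of $\partial B_{\rho_1}$ contracted. By Griffiths' inequality, $\log Z$ is supermodular in the couplings. Write $0$ for free and $1$ for wired. Then
\[
0\leq\log\frac{Z(I,\pi)Z(0,0)}{Z(I,0)Z(0,\pi)}\leq\log\frac{Z(1,1)Z(0,0)}{Z(1,0)Z(0,1)}=:\mathcal D.
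\]
Heating $B_{3\rho_1/4}\setminus B_{\rho_1/2}$ makes $\mathcal D$ negligible, by Lemma~\ref{l:dec}(a). For a heated edge $uu'$, \eqref{e:GHS} gives
\[
\partial\mathcal D/\partial J_{uu'}\leq\avg{\sigma_u\sigma_{u'}}_{1,1}-\avg{\sigma_u\sigma_{u'}}_{0,1}\leq m(u)m(u'),
\]
where $m=\Gamma(\cdot,B_\rho)$ with the outer boundary wired. By \eqref{e:GHS}, \eqref{e:arm} and \eqref{e:box}, $m(u)\lesssim\rho/\rho_1^2$. Thus $\mathcal D\lesssim\rho_1^{-2}\rho_1^4(\rho/\rho_1^2)^2$. So $Z(I,\pi)=c_IZ(\pi)(1+\tilde O((\rho/\rho')^2))$, where $Z(\pi)$ is the unmodified partition function and $c_I$ does not depend on $\pi$.

Now contract the plus sites of $\tau$ to $g_+$ and the minus sites to $g_-$, and expand the edges outside $B_{\rho_1}$ in the FK representation. This writes $Z^\tau(I)$ as a positive combination of differences $Z(I,\pi)-Z(I,\pi')$, where $\pi'$ merges the classes of $g_+$ and $g_-$. Only outside configurations that do not join $g_+$ to $g_-$ occur. Let $\mathcal O$ be this decreasing event, and let $\phi$ be the FK measure of the graph containing $g_\pm$. The relative error in $Z^\tau(I)\approx c_IZ^\tau$ is then $\tilde O((\rho/\rho')^2)/\phi[g_+\not\lr g_-\mid\mathcal O]$. By FKG, the denominator is at least $1-\phi[B_{\rho_1}\lr\partial B_{\rho'}]\geq1/2$.

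(c) We may assume $\rho\geq n^{3C}$. Let $\rho_1=\rho/(8n^C)$, $\rho_2=\rho_1/n^C$ and $m_\tau=\avg\sigma^\tau_{B_{\rho_1}}$. Let $g$ be the gradient of $m_\tau$, restricted to the edges of $B_{\rho_2}$. By (a) and the infrared bound,
\[
\|g\|_2^2=\avg{(g,\nabla\sigma)}^\tau_{B_{\rho_1}}\leq2\avg{|(g,\nabla\sigma)|}_{\Z^4}\leq C\|g\|_2.
\]
Average the resulting bound $\|g\|_2^2\leq C$ over $\tau$ in the infinite-volume measure. Conditioning on fewer spins decreases the $L^2$ norm. So translation invariance shows that, for every edge $uv$, the conditional expectation of $\sigma_u-\sigma_v$ given the spins outside $B_{2\rho_1}(u)$ has norm at most $C\rho_2^{-2}$. Another use of (a) gives the claim for neighbours. Sum along a path to conclude.
\end{proof}

\subsection{A decomposition into ferromagnets}

Let $\gamma>0$ be a small constant, fixed after Lemma~\ref{l:U4}. We use the parameters
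\begin{gather*}
K=\lceil e^{n^\gamma}\rceil,\qquad\epsilon=K^{-1},\qquad\kappa=K^{-20},\\
a=\lfloor LK^{-2100}\rfloor,\qquad R=a\kappa^{-20},\qquad r=RK^{500},\qquad b=rK^{100}.
\end{gather*}
Note that $K$ exceeds every power of $n$ and that $K=L^{o(1)}$. Except in Section~\ref{s:end}, we assume $\xi_\beta>L/K$.

Let $\bar\sigma_x$ be the average of the spins in $B_a(x)$, and put $\varphi=a\bar\sigma_0$. By \eqref{e:DSS} and \eqref{e:G}, the variance of $\varphi$ is bounded under every tilt. Together with \eqref{e:arm}, this gives
\begin{equation}\label{e:subg}
\avg{e^{t\varphi}}^\tau_{B_\rho}\leq e^{|t|+Ct^2}\qquad(\rho\geq Ka).
\end{equation}
For an FK configuration $\omega$ on $B_R$, define
\[
T(\omega)=a^{-6}\,\#\{(u,v)\in B_a^2:\ u,v\text{ lie in distinct clusters, both meeting }\partial B_R\}.
\]
Bounding the two arms separately gives $\E T\lesssim(a/R)^2$, which is just too weak for us. We gain a power by a block version of the martingale argument of Aizenman, Kesten and Newman \cite{AKN}.

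\begin{lemma}\label{l:arm}
For every boundary condition on $B_R$, $\E T\lesssim\kappa(a/R)^2$.
\end{lemma}

\begin{proof}
Replacing $R$ by $R'=R/n^C$ increases $T$. By Lemma~\ref{l:bc}(a), we may then work in the infinite-volume FK measure. Let $T_x$ be this larger variable, centred at $x$.

An \emph{arm} of the annulus $(\rho,\rho')$ is a cluster that joins $\partial B_\rho$ to $\partial B_{\rho'}$ in the configuration on the edges of $B_{\rho'}$ outside $B_\rho$. Given all edges outside the annulus,
\begin{equation}\label{e:arms}
\PP[\text{at least $k$ arms}]\leq(n^C\rho/\rho')^k.
\end{equation}
Indeed, explore the clusters one at a time. The unexplored edges are always dominated by the measure with both boundaries wired together, whose crossing probability is at most $2\Gamma(B_\rho,\partial B_{\rho'})$.

Put $a_1=a/\kappa$, $a_2=a/\kappa^2$ and $\Omega=B_{R'/2}$. Pack $B_{R'/n^{C'}}$ with disjoint \emph{blocks} $B_{a_2}(x)$. Let $-f$ be the number of clusters of $\omega|_\Omega$ that meet $\partial\Omega$. For each block, let
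\[
X_x=a^{-6}\#\{(u,v)\in B_a(x)^2:\ u\lr v\text{ in the block}\}.
\]
Both $f$ and $X_x$ are increasing.

\emph{One block.} Condition on the configuration $\omega'$ outside $B_{a_1}(x)$. Exploring the cluster of $u$ and then that of $v$ gives $\E[T_x|\omega']\lesssim a^2/a_1^2=\kappa^2$, by \eqref{e:arm}. This expectation vanishes unless each of the annuli $(a_1,a_2)$ and $(a_2,R')$ has at least two arms. By \eqref{e:arms}, that event has probability $\tilde O(\kappa^{-2}(a/R)^2)$. A third arm in $(a_1,a_2)$ costs another factor $\kappa$, so such configurations contribute $\tilde O(\kappa(a/R)^2)$ to $\E T_x$.

Suppose that $(a_1,a_2)$ has exactly two arms $S,S'$ and that $\E[T_x|\omega']>0$. The two arms then lie in distinct clusters of $\omega'|_\Omega$ that meet $\partial\Omega$. With connections taken inside the block, $f$ is therefore a constant plus $1_{S\lr S'}$, and
\[
T_x\leq T':=2a^{-6}\#\{(u,v)\in B_a(x)^2:\ u\lr S,\ v\lr S',\ S\not\lr S'\}.
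\]
Put $p=\PP[S\lr S'|\omega']$ and $t=\E[T'|\omega']$. The sum $X_x+T'$ counts the pairs connected once $S$ and $S'$ are identified, so it is increasing. Since $T'=0$ when $S\lr S'$, FKG gives
\[
\cov(f,X_x|\omega')\geq pt.
\]

Let $\Gamma$ refer to $B_{a_1}(x)$ with the clusters of the annulus contracted. Its FK measure is the conditional law, except that $S$ and $S'$ may be joined outside $\Omega$. This changes probabilities by a factor of at most $2$. Exploring the cluster of $S$ bounds the probability of the event in $T'$ by $2\Gamma(u,S)\Gamma(v,S')$. On $B_a(x)$, both factors are $\tilde O(1/a_1)$, and they oscillate by $\tilde O(a/a_1^2)$ by Lemma~\ref{l:bc}(c). By \eqref{e:RC} and the Cauchy--Schwarz inequality, with sums over $B_a(x)$,
\[
\Bigl(\sum_u\Gamma(S,u)\Gamma(u,S')\Bigr)^2\leq2\Gamma(S,S')\sum_{u,v}\Gamma(S,u)\Gamma(u,v)\Gamma(v,S')\lesssim p\,a^6/a_1^2.
\]
Hence $t\lesssim\kappa\sqrt p+\kappa^3$. Distinguishing whether $p\leq\kappa^4$, we get $t\lesssim\kappa^3+\kappa^{-4}pt$. Let $\mathcal E_x$ be the event that the block is joined to $\partial\Omega$ by edges outside it. We have shown
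\begin{equation}\label{e:oneblock}
\E T_x\lesssim\kappa(a/R)^2+\kappa^{-4}\,\E[1_{\mathcal E_x}\cov(f,X_x|\omega')].
\end{equation}

\emph{All blocks.} Let $\mathcal F_0$ be generated by the edges that lie in no block. Reveal the blocks one at a time, each time choosing one that is already joined to $\partial\Omega$ by revealed edges. This gives blocks $x_1,x_2,\dots$ and a filtration $\mathcal F_k$. Every block for which $\mathcal E_x$ holds is revealed, and by \eqref{e:arms} the expected number of revealed blocks is $\tilde O((R/a_2)^3)$.

By FKG, $\cov(f,X_{x_k}|\mathcal F_{k-1})$ is at least the conditional mean of $\cov(f,X_{x_k}|\omega')$. So the sum over blocks of the last expectation in \eqref{e:oneblock} is at most
\[
\E\Bigl[(f-\E[f|\mathcal F_0])\sum_k(X_{x_k}-\E[X_{x_k}|\mathcal F_{k-1}])\Bigr].
\]
The first factor is bounded by the number of arms of $(R'/n^{C'},R'/2)$, which is bounded in $L^2$ for large $C'$. The second factor is a martingale. Its increments have bounded conditional variance, by comparison with the wired block and \eqref{e:subg}. The sum is therefore $\tilde O((R/a_2)^{3/2})$.

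There are at least $n^{-C}(R/a_2)^4$ blocks. On average over them, the last term of \eqref{e:oneblock} is thus $\tilde O(\kappa^{-4}(a_2/R)^{5/2})=\tilde O(\kappa(a/R)^2)$.
\end{proof}

Write $\zeta$ for the spins on $\partial B_R$, and $\PP(\cdot|\zeta)$ for the joint law of spins and FK configuration in $B_R$.

\begin{proposition}\label{p:split}
There are numbers $w(\omega)\geq0$ such that
\begin{equation}\label{e:split}
1=l_+(\zeta)+l_-(\zeta)+\sum_\omega l_\omega(\zeta)+l_*(\zeta),\qquad l_\pm=\tfrac14\E[e^{\pm\epsilon\varphi}|\zeta],\qquad l_\omega=w(\omega)\PP(\omega|\zeta),
\end{equation}
with $0\leq l_*\lesssim\kappa\epsilon^2(a/R)^2$.

Let a ferromagnet on a subgraph of $\Z^4$ have couplings $\beta$ on $B_R$. Let $\Gamma^\omega$ be its two-point function after the open edges of $\omega$ are contracted and the closed ones deleted. For $y,y'\notin B_R$, put $\Delta=\Gamma(B_R,y)\Gamma(B_R,y')$. Then $|\Gamma^\omega-\Gamma|(y,y')\leq\Delta$, and
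\begin{equation}\label{e:drift}
\sum_\omega\avg{l_\omega}(\Gamma^\omega-\Gamma)(y,y')\leq-\frac{\epsilon^2}4\avg{\sigma_y\sigma_{y'};\varphi^2}+\tilde O\bigl(\kappa\epsilon^2(a/R)^2\Delta+e^{-n^3}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
For a cluster $\mathcal C$, put $q_{\mathcal C}=\epsilon a|\mathcal C\cap B_a|/|B_a|$. Then
\[
\psi(\omega,\zeta):=\E[\cosh\epsilon\varphi\,|\,\omega,\zeta]=\cosh\Bigl(\sum_{\mathcal C\cap\partial B_R\neq\emptyset}\zeta_{\mathcal C}q_{\mathcal C}\Bigr)\prod_{\mathcal C\cap\partial B_R=\emptyset}\cosh q_{\mathcal C}.
\]
Let $\bar\psi(\omega)=\psi(\omega,+)$. Since $\cosh(s+t)-\cosh(s-t)\leq2st\cosh(s+t)$ for $s,t\geq0$,
\[
0\leq\bar\psi-\psi\leq\epsilon^2T\bar\psi.
\]
The function $\bar\psi$ is increasing, and the law of $\omega$ given $\zeta$ is dominated by the wired law. By Jensen's inequality and \eqref{e:subg}, $\E[\bar\psi^K|\zeta]\leq\avg{e^{|\varphi|}}^+\leq C$. Thus $\E[\bar\psi1_{\bar\psi>3/2}|\zeta]\leq C(2/3)^K$.

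Set $w=(1-e^{-n^3})(1-\bar\psi/2)_+$ and $v=1-\bar\psi/2-w$. The last bound shows that $\E[v|\zeta]\geq0$ and that $\E[|v|\,|\zeta]$ is negligible. Now $l_*=\E[\frac12(\bar\psi-\psi)+v\,|\,\zeta]$, so Lemma~\ref{l:arm} gives the bounds on $l_*$.

By Griffiths' inequality and \eqref{e:GHS}, all ferromagnetic modifications inside $B_R$, including many-body ones, give values of $\Gamma(y,y')$ in a single interval of length $\Delta$. This bounds $\Gamma^\omega-\Gamma$. By \eqref{e:split}, the left side of \eqref{e:drift} equals
\[
-\tfrac12\avg{\sigma_y\sigma_{y'};\cosh\epsilon\varphi}-\avg{\sigma_y\sigma_{y'};l_*}.
\]
In the first term, Griffiths' inequality lets us keep only the quadratic part of $\cosh$.

For the second term, expand $\bar\psi-\psi=\sum_{A\neq\emptyset}\hat\psi_\omega(A)(1-\zeta_A)$ in products of the signs of the boundary clusters. The coefficients are nonnegative, and their sum is at most $\epsilon^2T\bar\psi$. Write $1-\zeta_A=2-(1+\zeta_A)$. The weights $\PP(\omega|\zeta)$ and $\PP(\omega|\zeta)(1+\zeta_A)$ are ferromagnetic modifications. So each has covariance with $\sigma_y\sigma_{y'}$ at most $2\Delta\avg{\PP(\omega|\zeta)}$ in absolute value. Sum over $A$ and $\omega$, and apply Lemma~\ref{l:arm} again.
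\end{proof}

\subsection{Iterating the decomposition}

Let the \emph{grid} $\cS$ be the set of sites of $\Lambda$ with a coordinate in $b\Z$. The components of $\Lambda\setminus\cS$ are called \emph{cells}. Put
\[
\theta=\frac{\epsilon^2a^2}{2L^4},\qquad N=\Bigl\lceil\frac{K^2}{L^2\theta}\Bigr\rceil.
\]
Sample $\sigma$ from $\nu$ and repeat the following step $N$ times. Choose $x$ uniformly in a fixed cube of $L^4$ sites containing $\Lambda$. If $B_{5r}(x)$ is not contained in an unused cell, do nothing. Otherwise declare that cell used, and choose an outcome $+$, $-$, $\omega$ or $*$ with the probabilities \eqref{e:split}, translated to $x$. For the outcome $*$, also reveal $\zeta$.

Consider the conditional law of the spins outside the used balls $B_R(x)$, given the first $k$ steps. It is a marginal of a measure $\nu_k$ on a ferromagnet $\cG_k$ with an external field. Indeed, the outcomes $\pm$ only add a field, $\omega$ contracts and deletes edges, and $*$ deletes $B_R(x)$ and adds a field. The boundary condition is part of the field. Let $\Gamma_k$ and $\avg\cdot_k$ refer to $\cG_k$ \emph{without} field.

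Let $W_k$ be $\Lambda$ with the used balls $B_r(x)$ removed. Let $V_k\subset W_k$ be the set of $x$ for which $B_{5r}(x)$ lies in an unused cell. Since $Nb^4\leq K^{-100}L^4$, we have $|\Lambda\setminus V_k|\leq CK^{-100}L^4$. Write $\|\cdot\|$ for the operator norm on $\ell^2(\Lambda)$, and $\|\cdot\|_U$ for that of the restriction to $U\times U$. By Schur's test,
\begin{equation}\label{e:schur}
\|H\|\leq CL^2,\qquad\|1_{\Lambda\setminus V_k}H\|\leq CK^{-25}L^2.
\end{equation}

We also follow a heated copy of $\cG_k$. Let $\ell=n^7L/K$. Let $\Gamma'_k$ be the two-point function after all edges with both ends in $W_k$ are heated at scale $\ell$. Put $H'(y,y')=H(y,y')\exp(-n^2\min\{|y-y'|/\ell,1\})$. By \eqref{e:G} and \eqref{e:arm}, $\Gamma_0'\leq C_0H'$. Finally, let
\[
D_i(y,y')=\frac12\sum_{x\in V_i:\ |x-y|,|x-y'|>r}\avg{\sigma_y\sigma_{y'};\bar\sigma_x^2}_i\geq0.
\]
Let $\vartheta$ be the first $k$ for which one of the inequalities
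\begin{equation}\label{e:flow}
\Gamma_k\leq\Gamma_j-\theta\sum_{i=j}^{k-1}D_i+K^{-17}H\quad(0\leq j\leq k),\qquad\Gamma_k'\leq2C_0H'
\end{equation}
fails somewhere on $W_k\times W_k$. For $k<\vartheta$ we have in particular
\begin{equation}\label{e:IR}
\Gamma_k(y,y')\leq G(y-y')+K^{-17}H(y,y')\leq CH(y,y')\qquad(y,y'\in W_k).
\end{equation}
Let $x\in V_k$, $y\in W_k$, $\rho\leq r$ and $|x-y|\geq5\rho$. Conditioning on $\partial B_\rho(x)$ and using Lemmas~\ref{l:bc}(c) and~\ref{l:dec}(b), we also get
\begin{equation}\label{e:harnack}
|\Gamma_k(u,y)-\Gamma_k(x,y)|\lesssim\frac{|u-x|}{\rho^2}\,\Gamma_k(B_\rho(x),y)\lesssim\frac{|u-x|}{\rho}H(x,y)\qquad(u\in B_{\rho/2}(x)).
\end{equation}

\begin{lemma}\label{l:conc}
For every value of $\sigma_\cS$, $\PP[\vartheta\leq N\,|\,\sigma_\cS]\leq e^{-K}$.
\end{lemma}

\begin{proof}
Let $k<\vartheta$, suppose that $x\in V_k$ is chosen next, and let $y,y'\in W_k\setminus B_r(x)$. Put $\Theta_x=H(y,x)H(x,y')$. By Lemma~\ref{l:dec}(b), the increment of $\Gamma_k(y,y')$ is at most $\Delta\lesssim R^2\Theta_x$ in absolute value. It vanishes for the outcomes $\pm$ and is nonpositive for $*$.

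The cells are independent given $\sigma_\cS$. So by Lemma~\ref{l:bc}(b), the conditional probability of the outcome $\omega$ is $\avg{l_\omega}_k(1+\tilde O(R^2/r^2))$. Since $R^4/r^2\leq\kappa\epsilon^2a^2$, \eqref{e:drift} bounds the conditional mean of the increment by
\[
-\tfrac14\epsilon^2a^2\avg{\sigma_y\sigma_{y'};\bar\sigma_x^2}_k+\tilde O(\kappa\epsilon^2a^2\Theta_x).
\]
Set the increment to zero if $y$ or $y'$ is not in $W_{k+1}$. With $H=H(y,y')$, we have
\[
\Theta_x\leq Cr^{-2}H,\qquad\sum_x\Theta_x\lesssim L^2H,\qquad\sum_x\Theta_x^2\lesssim H^2.
\]
After averaging over $x$, the drift is thus at most $-\theta D_k$ plus errors whose sum over all steps is $\tilde O(\kappa K^2H)$. The martingale part, stopped at $\vartheta$, has jumps $\tilde O(R^2r^{-2}H)$ and total conditional variance $\tilde O(NR^4L^{-4}H^2)$. These are at most $K^{-100}H$ and $K^{-100}H^2$. By Freedman's inequality \cite{Fr}, it stays within $K^{-20}H$ of zero except with probability $2\exp(-cK^{60})$.

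For $\Gamma'_k$, first restore the couplings of the edges meeting $B_r(x)$. They change by $s=n^{12}\ell^{-2}$. Lebowitz's inequality gives
\begin{equation}\label{e:Leb}
\partial\Gamma(y,y')/\partial J_{vv'}\leq\Gamma(y,v)\Gamma(v',y')+\Gamma(y,v')\Gamma(v,y').
\end{equation}
Since $sr^2\leq K^{-100}$, the bound $3C_0H'$ persists during the restoration. The resulting increase is $\tilde O(sr^4H'(y,x)H'(x,y'))$, and $sr^4\leq\kappa\epsilon^2a^2$. The exponent in $H'$ is subadditive, so the estimates above now apply with $H'$ in place of $H$. We discard the negative drift.

A union bound over $y,y'$ completes the proof.
\end{proof}

Put $\lambda_k=\|\Gamma_k\|_{V_k}$. Let $U_4$ be the fourth cumulant under $\avg\cdot_k$, and define
\[
E_k(y,y')=\sum_{x\in V_k}|U_4(\sigma_y,\sigma_{y'},\bar\sigma_x,\bar\sigma_x)|.
\]
The next lemma extends the triviality bound of Aizenman and Duminil-Copin \cite{ADC} to the graphs $\cG_k$. It is proved in Section~\ref{s:U4}.

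\begin{lemma}\label{l:U4}
There is $c_0\in(0,1)$, independent of $\gamma$, such that for $k<\vartheta$,
\[
\|E_k\|_{V_k}\leq\delta\lambda_k^2+K^{-15}L^4,\qquad\delta=Cn^{-c_0}\log K.
\]
\end{lemma}

We fix $\gamma=c_0/3$, so that $\delta\log K\leq1$.

\begin{lemma}\label{l:ric}
For $k<\vartheta$, $\|\Gamma_k\|_{W_k}\leq(1+C\delta)/(cL^{-2}+k\theta)$.
\end{lemma}

\begin{proof}
Let $j\leq i<k$ and $x,y\in V_k$. By \eqref{e:harnack} and \eqref{e:flow},
\[
\avg{\sigma_y\bar\sigma_x}_i1_{|x-y|>5r}\geq\Gamma_k(y,x)-e(y,x),\qquad e=2K^{-17}H+CH1_{|x-y|\leq5r}.
\]
Here $\|e\|\leq CK^{-17}L^2$. Since $\avg{\sigma_y\sigma_{y'};\bar\sigma_x^2}=2\avg{\sigma_y\bar\sigma_x}\avg{\bar\sigma_x\sigma_{y'}}+U_4$, we obtain the entrywise inequality $D_i\geq\Gamma_k^2-\Gamma_ke-e\Gamma_k-E_i$ between matrices on $V_k$.

The norm is monotone on nonnegative matrices, and $\lambda_i\leq\lambda_j+CK^{-17}L^2$. Measure $\lambda$ in units of $L^2$ and time $k\theta$ in units of $L^{-2}$. For $h=(k-j)\theta\leq1$, \eqref{e:flow} and Lemma~\ref{l:U4} then give
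\[
\lambda_k+h\lambda_k^2\leq\lambda_j+h\delta\lambda_j^2+K^{-12}.
\]
Let $\mu_k=(c+(1-2\delta)k\theta)^{-1}$, with $c$ so small that $\lambda_0\leq\mu_0$. Take $h\in[\frac1{2K},\frac1K]$. Then $\mu_j-\mu_k=(1-2\delta)h\mu_j\mu_k$, $\mu_j\leq(1+C/K)\mu_k$ and $\mu_k\geq cK^{-2}$. It follows that
\[
\mu_j+h\delta\mu_j^2+K^{-12}\leq\mu_k+h\mu_k^2.
\]
By induction, $\lambda\leq\mu$ along a mesh of step $h$. Between mesh points, $\lambda_i\leq\lambda_j+CK^{-17}\leq(1+C/K)\mu_i$. By \eqref{e:schur}, passing from $V_k$ to $W_k$ adds at most $CK^{-25}$.
\end{proof}

\begin{lemma}\label{l:var}
For every function $f$ of $\sigma_\cS$, $\var_\nu(f)\leq CK^2\,\E[1_{\vartheta>N}\var_{\nu_N}(f)]$.
\end{lemma}

\begin{proof}
Let $k<\vartheta$ and take all covariances under $\nu_k$. A step at $x\in V_k$ lowers the expected variance by $\sum_l\cov(f,l)^2/\nu_k(l)$. Here $l$ runs over $l_\pm$, the $l_\omega$, and the functions $l_*1_{\zeta=\zeta_0}$.

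Let $v_x$ be the variance of $\nu_k(f|\sigma_{\partial B_r(x)})$. For a function $g$ of the spins in $B_R(x)$, $|\cov(f,g)|$ is at most $\sqrt{v_x}$ times the oscillation of $\avg g^\tau_{B_r(x)}$ in $\tau$. By Lemma~\ref{l:bc}(b), the $l_\omega$ therefore contribute $\tilde O(R^4/r^4)v_x$ in total. By Lemma~\ref{l:bc}(a), the outcome $*$ contributes $\tilde O(\kappa\epsilon^2a^2/r^2)v_x$.

Since $\nu_k(l_\pm)\geq e^{-\epsilon}/4$, the outcomes $\pm$ contribute at most
\[
\tfrac12e^\epsilon\bigl(\cov(f,\cosh\epsilon\varphi)^2+\cov(f,\sinh\epsilon\varphi)^2\bigr),\qquad\varphi=a\bar\sigma_x.
\]
The first square is again $\tilde O(R^4/r^4)v_x$. For $\sinh\epsilon\varphi-\epsilon\varphi$, the oscillation is $\tilde O(\epsilon^3a/r)$, by Lemma~\ref{l:bc}(a) and \eqref{e:subg}. So the total loss at $x$ is at most
\begin{equation}\label{e:loss}
\tfrac12\epsilon^2a^2\bigl[(1+C\epsilon)\cov(f,\bar\sigma_x)^2+\tilde O(\epsilon^3r^{-2})v_x\bigr].
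\end{equation}

By \eqref{e:DSS}, $\sum_x\cov(f,\bar\sigma_x)^2\leq\|\Gamma_k\|_{W_k}\var(f)$. By Lemma~\ref{l:dec} and \eqref{e:IR}, the maximal correlation between $B_r(x)$ and $B_r(x')$ is $\tilde O(r^2H(x,x'))$ for $x,x'\in V_k$. The norm of a sum of orthogonal projections $\Pi_x$ is at most that of the matrix $(\|\Pi_x\Pi_{x'}\|)$. Hence $\sum_xv_x\lesssim r^2L^2\var(f)$.

Average \eqref{e:loss} over $x$ and use Lemma~\ref{l:ric}. The step removes at most a fraction
\[
p_k=\frac{(1+C\delta)\theta}{cL^{-2}+k\theta}+\tilde O(\epsilon^3L^2\theta)
\]
of the variance. Each $p_k$ is less than $1/K$, and $\sum_{k<N}p_k\leq2\log K+C$. Therefore
\[
\E[1_{\vartheta>N}\var_{\nu_N}(f)]\geq cK^{-2}\var_\nu(f)-\E[1_{\vartheta\leq N}\var_{\nu_\vartheta}(f)].
\]
The last term is at most $\E[1_{\vartheta\leq N}(f-\nu(f))^2]\leq e^{-K}\var_\nu(f)$, by Lemma~\ref{l:conc}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm}}\label{s:end}

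Fix $\beta$. Let $C_{\rm P}(L)$ and $C_{\rm LS}(L)$ be the largest constants in the spectral gap inequality and in the LSI, over all boxes with sides at most $L$ and all boundary conditions.

\emph{The final ferromagnet is massive.} Assume $\xi_\beta>L/K$ and $\vartheta>N$. Write $\Gamma=\Gamma_N$ and $W=W_N$. By Lemma~\ref{l:ric}, $\|\Gamma\|_W\leq CL^2/K^2$.

Let $y,y'\in W$ with $|y-y'|>4\ell$, and heat the edges inside $W\cap B_{3\ell}(y)$ at scale $\ell$. Apply the Simon--Lieb inequality to a box between $B_\ell(y)$ and $B_{2\ell}(y)$ whose boundary lies on the grid. By the bound on $\Gamma'_N$ in \eqref{e:flow}, the heated correlation is at most $L^4e^{-n^2}$. So \eqref{e:Leb} gives
\[
\Gamma(y,y')\leq L^4e^{-n^2}+Cn^{12}\ell^{-2}\sum_{v\sim v'\text{ in }W\cap B_{3\ell}(y)}\Gamma(y,v)\Gamma(v',y').
\]
Let $u_j$ be the $\ell^2$ norm of $\Gamma(\cdot,y')$ on $W\setminus B_{4j\ell}(y')$. As $n^{12}\ell^{-2}\|\Gamma\|_W\leq Cn^{-2}$, we get $u_{j+1}\leq\frac12u_j+L^6e^{-n^2}$. Hence
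\begin{equation}\label{e:mass}
\Gamma(y,y')\leq e^{-cn^2}\qquad(y,y'\in W,\ |y-y'|>4n^2\ell).
\end{equation}

\emph{The spectral gap.} Choose a multiple $\ell'\in[5n^2\ell,6n^2\ell]$ of $b$. Let $A_i$ and $A_i'$ be the sets of sites whose $i$th coordinate is an even, respectively odd, multiple of $\ell'$. By \eqref{e:mass}, \eqref{e:GHS} and Lemma~\ref{l:dec}(a), their maximal correlation under $\nu_N$ is at most $1/2$. This remains true after conditioning on any spins. Thus
\[
\var(f)\leq2\E\var(f|\sigma_{A_i})+2\E\var(f|\sigma_{A_i'}).
\]
Apply this for $i=1,\dots,4$ and tensorise. We obtain $\var_{\nu_N}(f)\leq16\sum_B\nu_N(\var(f|\sigma_{B^c}))$. The sum runs over $16$ families of disjoint boxes with sides less than $2\ell'$, cut out by hyperplanes of the grid.

Given $F$, take $f=\nu(F|\sigma_\cS)$. Conditioning on less increases the expected variance, so
\[
\E\,\nu_N(\var(f|\sigma_{B^c}))\leq\nu(\var(f|\sigma_{\cS\setminus B}))\leq\nu(\var(F|\sigma_{B^c})).
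\]
The second step holds because the conditional expectation of $\nu(F|\sigma_{B^c})$ given $\sigma_\cS$ depends only on $\sigma_{\cS\setminus B}$. Independence of the cells also gives $\nu(\var(F|\sigma_\cS))\leq\sum_B\nu(\var(F|\sigma_{B^c}))$. With Lemma~\ref{l:var}, we conclude that
\[
\var_\nu(F)\leq CK^2\sum_B\nu(\var(F|\sigma_{B^c})).
\]
If $\xi_\beta\leq L/K$, the same bound holds without any decomposition, because \eqref{e:mass} then follows from \eqref{e:G}. In both cases,
\begin{equation}\label{e:rec}
C_{\rm P}(L)\leq CK^2\,C_{\rm P}(n^{10}L/K).
\end{equation}
Each use of \eqref{e:rec} changes the bound on $C_{\rm P}(L)/L^2$ by a factor $n^C$, and $O(n^{1-\gamma})$ uses reduce $L$ to a constant. Therefore $C_{\rm P}(L)\leq CL^2\exp(Cn^{1-\gamma}\log n)$, uniformly in $\beta\leq\beta_c$.

\emph{The LSI.} Now define $A_i,A_i'$ with $\ell'=\lfloor L/16\rfloor$. We claim that the constant $J$ of Lemma~\ref{l:dec}(a) for these two sets is $\tilde O(1)$. By Griffiths' inequality we may compute it in a concentric cube of side $5L$, keeping the two sets fixed. Heating the edges at distance between $\ell'/4$ and $\ell'/2$ from $A_i$ makes $J$ negligible. For such an edge, $2\partial J/\partial J_{uv}$ is the difference of $\avg{\sigma_u\sigma_v}$ between the conditions $(+,+)$ and $(+,-)$ on the two sets. This is $\tilde O(L^{-2})$ by Lemma~\ref{l:bc}(b). There are $O(L^4)$ edges, each changed by $\tilde O(L^{-2})$, which proves the claim.

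Relative entropy with respect to a product measure is superadditive. With Lemma~\ref{l:dec}(a), this gives
\[
\ent_\nu(F^2)\leq\nu(\ent(F^2|\sigma_{A_i}))+\nu(\ent(F^2|\sigma_{A_i'}))+CJ\,\nu(F^2),
\]
also after conditioning on any spins. Apply this in the four directions and tensorise. Then use Rothaus' inequality $\ent(F^2)\leq\ent((F-\nu(F))^2)+2\var(F)$ \cite{Ro}. The result is
\[
C_{\rm LS}(L)\leq16\,C_{\rm LS}(L/8)+n^CC_{\rm P}(L).
\]
Since $16<8^2$, this proves \eqref{e:LSI} with $L$ in place of $\cL$.

Above the scale $L_0=C\xi_\beta(\log2\xi_\beta)^5$ we use the standard recursion of \cite{Cesi}. It rests on the fact that, if $(\sigma_A,\sigma_{A'})$ has density $1+O(\eta)$ with respect to the product of its marginals and $\eta$ is small, then the entropy is at most $1+O(\eta)$ times the sum of the two conditional entropies. Cover a box with longest side $L\geq L_0$ by two boxes in which that side is at most $2L/3$, with an overlap of width $L/(10n^2)$. By \eqref{e:G}, \eqref{e:GHS} and Lemma~\ref{l:dec}(a), $\eta\leq1/L$. Averaging over $n^2$ disjoint positions of the overlap, the cut costs a factor $1+Cn^{-2}$. These factors have a bounded product, so $C_{\rm LS}(L)\leq C\,C_{\rm LS}(L_0)$. By \eqref{e:arm}, this proves \eqref{e:LSI}.

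\emph{The lower bound.} Take $F=\sum_x\sigma_x$, so that $\sum_x|\nabla_xF|^2=4|\Lambda|$. Let $\rho=\min\{L,\xi_\beta\}/10$, which we may assume large. Let $u$ be at distance at least $\rho$ from $\Lambda^c$, and let $|u-v|\leq\rho(\log\rho)^{-4}$. By \eqref{e:GHS}, \eqref{e:G} and \eqref{e:arm},
\[
\nu(\sigma_u\sigma_v)\geq G(u-v)-C(\log\rho)^5\rho^{-2}\geq\tfrac12G(u-v).
\]
Thus $\var_\nu(F)\geq c|\Lambda|\rho^2(\log\rho)^{-9}$. Finally, $c/(\beta_c-\beta)\leq\chi\leq C\xi_\beta^2$, so $\rho\geq c\cL$. \qed

\subsection{Proof of Lemma~\ref{l:U4}}\label{s:U4}

We drop the index $k$. Put $\chi_\rho=\sum_{B_\rho}G$ and $\mathsf B_\rho=\sum_{B_\rho}G^2$. We need three results from \cite{ADC}.

First, in any ferromagnet \cite[Section~3]{ADC},
\begin{equation}\label{e:U4}
|U_4(\sigma_y,\sigma_{y'},\sigma_u,\sigma_{u'})|\leq2\Gamma(y,u)\Gamma(y',u')\,\bP^{yu,\emptyset}\otimes\bP^{y'u',\emptyset}[\cT\neq\emptyset],
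\end{equation}
where $\cT$ is the intersection of the cluster of $y$ in the first pair of currents with that of $y'$ in the second.

Second, $\chi_{\rho'}/\rho'^2\leq C\chi_\rho/\rho^2$ for $1\leq\rho\leq\rho'$ \cite[Theorem~5.6]{ADC}.

Third, intersections on $\Z^4$ come in clusters \cite[Lemma~4.2 and Proposition~6.1]{ADC}. For a large constant $D$, let $\ell_0=0$ and $\ell_{j+1}=\inf\{\rho:\mathsf B_\rho\geq D\mathsf B_{\ell_j}\}$. Let $M_w$ be the number of $j\leq J$ for which $\cT$ meets the annulus with radii $\ell_j,\ell_{j+1}$ around $w$. A nonempty set $\cT\subset\Z^4$ satisfies $|\cT|\geq2^{\min_{w\in\cT}M_w/5}$. There is $c_1>0$ such that on $\Z^4$, with $\cT$ the intersection of the two clusters of $w$,
\begin{equation}\label{e:ADC}
\bP^{wu_1,wu_2}\otimes\bP^{wu_3,wu_4}[M_w<c_1J]\leq C2^{-c_1J},
\end{equation}
provided $\ell_{J+1}$ is below the correlation length and the $u_i$ are at mutual distances greater than $2\ell_J$.

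Let $\rho=L^{1/2500}$ and $\mathsf B=\mathsf B_\rho\leq Cn$. Take $J$ maximal with $\ell_{J+1}\leq\rho$. Then $\mathsf B\leq CD^J$. Call $(w,v)\in V\times W$ \emph{good} if $|w-v|\geq L^{9/10}$ and $\Gamma(w,v)\geq L^{-21/10}$. We first show that in $\cG$, for four good pairs $(w,v_i)$,
\begin{equation}\label{e:clust}
\bP^{wv_1,wv_2}\otimes\bP^{wv_3,wv_4}[M_w<c_1J]\leq C(\mathsf B^{-c}+n^{-1/3}).
\end{equation}
Translate so that $w=0$.

\emph{Step 1: moving a source inwards.} This step adapts the proof of the mixing theorem in \cite{ADC}. Let $(0,v)$ be good, and put $B=B_{L^{1/10}}$ and $m=L^{1/100}$. For $u,u'\in B$, both $\Gamma(u,u')$ and $G(u-u')$ are within $\tilde O(r^{-2})$ of the free two-point function of $B_r$. By \eqref{e:G} and \eqref{e:harnack},
\[
\Gamma(u,u')=(1+O(L^{-1/3}))G(u-u'),\qquad\Gamma(u,v)=(1+O(L^{-1/3}))\Gamma(0,v).
\]
Let $\rho_j=n^{5j}L^{1/20}$ for $1\leq j\leq I$, where $I\geq cn/\log n$ is maximal with $\rho_I\leq L^{1/10}$. Define
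\[
S_j=B_{\rho_j}\setminus B_{L^{1/25}},\qquad g_j=\sum_{S_j}G\geq c\rho_j^2/n,\qquad\alpha(u)=\frac1I\sum_j\frac{1_{u\in S_j}}{g_j}.
\]
Then $\pi=\alpha G$ is a probability measure. Under $\bP^{0v,\emptyset}$, let $Y=\sum_u\alpha(u)1_{u\lr v}$. By \eqref{e:RC}, up to factors $1+O(L^{-1/3})$, $Y$ has mean $1$ and second moment at most
\[
\frac1{I^2}\sum_{i,j}\frac1{g_ig_j}\sum_{u\in S_i,\,u'\in S_j}(G(u)+G(u'))G(u-u').
\]
For $i=j$, the inner sum is at most $2g_j\chi_{2\rho_j}\leq Cg_j^2$. For $i<j$, it is at most $g_i(g_j+C\rho_i\rho_j)+Cn\rho_i^4\leq(1+1/n)g_ig_j$. Hence $\E|Y-1|\leq Cn^{-1/3}$.

Define $Y'$ like $Y$, but using only edges outside $B_m$. Let $\mathcal E$ be an event that depends only on the first current inside $B_m$. Switching on the edges outside $B_m$ gives
\[
\bP^{0v,\emptyset}[\mathcal E,\ u\lr v\text{ outside }B_m]=\frac{\Gamma(0,u)\Gamma(u,v)}{\Gamma(0,v)}\,\bP^{0u,uv}[\mathcal E,\ u\lr v\text{ outside }B_m].
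\]
On the right, the connection can fail only if the second current joins $u$ to $B_m$. By \eqref{e:RC}, this has probability at most $Cm^4L^{-2/25}=CL^{-1/25}$. Thus $\E|Y'-1|\leq Cn^{-1/3}$ as well, and
\[
\bP^{0v}[\mathcal E]\leq\E[Y'1_{\mathcal E}]+Cn^{-1/3}\leq2\sum_u\pi(u)\bP^{0u}[\mathcal E]+Cn^{-1/3}.
\]

\emph{Step 2: passing to $\Z^4$.} Let $B'=B_{L^{4/5}}$. By switching and Lebowitz's inequality,
\[
\bP^{0u}[B\lr\partial B']\leq\sum_{p\in B,\,q\in\partial B'}\frac{\avg{\sigma_0\sigma_u\sigma_p\sigma_q}\Gamma(p,q)}{\Gamma(0,u)}\lesssim L^{-1/5}.
\]
Off this event, consider the set $A$ of edges touching a cluster that meets $B$. The probability of given values of $A$ and of the current on it is an explicit weight times $\avg{\exp(-\beta\sum_{pq\in A}\sigma_p\sigma_q)}/\Gamma(0,u)$. By Lemma~\ref{l:bc}(a), this is at most twice its value on $\Z^4$. Hence
\[
\bP^{0v}[\mathcal E]\leq4\sum_u\pi(u)\bP^{0u}_{\Z^4}[\mathcal E]+Cn^{-1/3}.
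\]
Let $M_0'\leq M_0$ be defined using only connections inside $B_m$. Apply the last bound to the four currents in turn, with the event $\{M_0'<c_1J\}$. Four independent points with law $\pi$ are at mutual distances greater than $2\rho$, except with probability $L^{-c}$.

To deduce \eqref{e:clust} from \eqref{e:ADC}, it remains to show that $M_0'=M_0$ on $\Z^4$, except with probability $L^{-c}$. Let $m'=L^{1/500}$. By the chain rule for backbones, the backbone from $0$ to $u$ visits $B_{m'}$ after $\partial B_m$ with probability at most
\[
\sum_{p\in\partial B_m,\,q\in B_{m'}}\frac{G(p)G(p-q)G(q-u)}{G(u)}\lesssim\frac{m'^4}m.
\]
Suppose that neither backbone of a pair of currents does so. Consider a point of $B_\rho$ that is connected to $0$, but not inside $B_m$. It must be joined to $\partial B_{m'}$ by a path avoiding both backbones. Given the backbones, the remaining currents are sourceless currents on subgraphs. So by switching, such a point exists with probability at most $\sum_{p\in B_\rho,\,q\in\partial B_{m'}}G(p-q)^2\leq C\rho^4/m'$. Both bounds are negative powers of $L$, and \eqref{e:clust} follows.

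\emph{Step 3: intersections outside $V$.} We now bound \eqref{e:U4} for $x,y,y'\in V$ and $u,u'\in B_a(x)$. Let $B_r(x_i)$ be a used ball. We claim that
\begin{equation}\label{e:hit}
\Gamma(y,u)\,\bP^{yu,\emptyset}[y\lr B_r(x_i)]\lesssim r^2H(y,x_i)H(x_i,u).
\end{equation}
Split each edge of $B_{3r}(x_i)\setminus B_{2r}(x_i)$ into a heated edge and a parallel weak edge of coupling $s=n^{12}r^{-2}$. Equivalently, mark each unit of current there as weak with probability $s/\beta$. Given its support and parities, a current has bounded mean on each edge. By \eqref{e:RC}, the event that the cluster of $y$ contains a weak unit therefore contributes at most $Cs\sum_p\Gamma(y,p)\Gamma(p,u)$, with $p$ in the annulus. This is within the bound \eqref{e:hit}.

On the complementary event, condition on all clusters that contain weak units. The remaining currents live on a subgraph of the heated graph, so by \eqref{e:RC} their contribution is negligible. This proves \eqref{e:hit}.

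Use \eqref{e:hit} for both pairs of currents when $\cT$ meets a used ball, and use \eqref{e:RC} when $\cT$ meets $W\setminus V$. Since $\sum_xH(x,w)^2\leq Cn$, these two cases contribute $\tilde O(H1_{\Lambda\setminus V}H)$ to the matrix $E$. By \eqref{e:schur}, this has norm $\tilde O(K^{-50}L^4)$.

\emph{Step 4: intersections inside $V$.} If $\emptyset\neq\cT\subset V$, then $1\leq\sum_{w\in\cT}(2^{-c_1J/5}+1_{M_w<c_1J})$. By switching, this case contributes to \eqref{e:U4} at most
\[
2\sum_{w\in V}\Gamma(y,w)\Gamma(y',w)\Gamma(u,w)\Gamma(u',w)\Bigl(2^{-c_1J/5}+\bP^{wy,wu}\otimes\bP^{wy',wu'}[M_w<c_1J]\Bigr).
\]
On pairs that are not good, $\Gamma\leq CH1_{|\cdot|<L^{9/10}}+L^{-21/10}$. This kernel has norm $O(L^{19/10})$, and its average over a ball of radius $a$ is $O(L^{-21/10})$. So the terms containing such a pair contribute $\tilde O(L^{39/10})$ to $\|E\|_V$. By \eqref{e:clust}, the remaining terms contribute at most
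\begin{equation}\label{e:main}
C(\mathsf B^{-c}+n^{-1/3})\,\lambda^2\,\max_{w\in V}\sum_{x\in V}\avg{\bar\sigma_x\sigma_w}^2.
\end{equation}

Put $Z=\chi_\rho/\rho^2$. The Cauchy--Schwarz inequality on dyadic shells gives $\sum_{2^j\leq\rho}(\chi_{2^j}/4^j)^2\leq C\mathsf B$. Each term is at least $cZ^2$, so $Z^2\leq C\mathsf B/n$. For $\rho'\geq\rho$ we have $\chi_{\rho'}\leq CZ\rho'^2$. By the Messager--Miracle-Sol\'e inequality, also $G(p)\leq CZ|p|^{-2}$ for $|p|\geq4\rho$. With \eqref{e:IR}, this gives
\[
\avg{\bar\sigma_x\sigma_w}\leq C(Z+K^{-17})(a+|x-w|)^{-2}.
\]
The maximum in \eqref{e:main} is thus at most $C(\mathsf B/n)\log(L/a)\leq C(\mathsf B/n)\log K$. Since $1\leq\mathsf B\leq Cn$, \eqref{e:main} is at most $Cn^{-c_0}(\log K)\lambda^2$. \qed

\section{Remarks and extensions}

(i) The relaxation time is expected to be $\cL^2$ times a power of $\log\cL$. Theorem~\ref{thm} does not reach this precision, because \eqref{e:rec} loses a power of $\log L$ at each use.

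\smallskip\noindent
(ii) The identity \eqref{e:split} plays the role of the Gaussian convolution in \cite{BB}. Its terms $l_\pm$ supply the random field. The remainder $1-\frac12\cosh\epsilon\varphi$ supplies the mass, and Proposition~\ref{p:split} shows that, seen from outside $B_R$, it is a mixture of zero-field ferromagnets up to a small error. In \cite{BD} the mass comes instead from lowering $\beta$. In four dimensions this is expected to be less efficient by the logarithmic factor in the susceptibility.

\smallskip\noindent
(iii) Every estimate except the main term of Lemma~\ref{l:U4} tolerates the loss of a power of $\log L$. For this reason the proof needs neither a small coupling constant nor the exact logarithmic corrections.

\smallskip\noindent
(iv) The proof uses that the external field is supported on the boundary, and that $\Gamma_0\leq G$. It therefore does not cover fields in the bulk, or the critical model on a torus.

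\end{document}
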